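\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ker}{Ker}

\title{Slice knots, Whitehead fusions and\\ the eta invariant ribbonness obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare topologically slice knots with ribbon knots in two ways. We first give a three--dimensional description of all topologically slice knots. A knot is topologically slice if and only if its sum with some ribbon knot can be obtained by banding together unknots and parallel copies of the components of a ramified five--fold Whitehead double of the Hopf link. We then show that for a topologically slice knot of genus $g$ the eta invariants in Friedl's ribbonness obstruction are even integers of absolute value at most $\max\{0,2g-4\}$, in all dimensions and on a single metabolizer. In particular slice knots of genus at most two satisfy the ribbonness obstruction, and the theorems of Gilmer and Letsche hold for them. We also answer Friedl's questions on tensor products and on the two halves of a doubly slicing sphere.

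\medskip\noindent{\bf AMS Classification}\quad 57K10, 57K40, 57N70\\
{\bf Keywords}\quad Knot concordance, ribbon knot, Casson tower, eta invariant
\end{abstract}

\section{Introduction}

\subsection{Slice knots and ribbon knots}

A knot $K\subset S^3$ will be called \emph{slice} if it bounds a locally flat disk in $D^4$, and \emph{smoothly slice} if the disk can be chosen smooth. The evident smoothly slice knots are the ribbon knots, which arise by banding together the components of an unlink. Fox's question whether there are any others is open (cf.\ \cite{DHJM26} for a recent account). By an observation of Casson, $K$ is smoothly slice if and only if $K\#R$ is ribbon for some ribbon knot $R$. Smooth sliceness therefore has a purely three--dimensional description.

In the topological category one has instead a list of constructions. Knots with trivial Alexander polynomial are slice \cite{FQ90}, and further families were found by Friedl and Teichner \cite{FT05} and by Cochran, Friedl and Teichner \cite{CFT09}. Hedden, Livingston and Ruberman \cite{HLR12} showed that the first family does not account for all slice knots, even up to smooth concordance.

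On the side of obstructions, Friedl \cite{Fr04} recast the invariants of Casson and Gordon \cite{CG86} as eta invariants of metabelian representations. He proved one vanishing theorem for slice knots and an apparently stronger one for ribbon knots. In the second the dimension of the representation is arbitrary, and one metabolizer of the Blanchfield pairing serves for all dimensions. He asked whether the difference could be used to disprove the ribbon conjecture. He also found that the same difference causes gaps in the sliceness obstruction theorems of Gilmer \cite{Gi93} and Letsche \cite{Le00}.

\subsection{Summary of results}

In section \ref{sec:basic} we define an explicit class of knots, the \emph{Whitehead fusions}. They are built like ribbon knots, except that one may also use parallel copies of the components of an iterated ramified Whitehead double of the Hopf link. In theorem \ref{thm:fusion} we show that $K$ is slice if and only if $K\#R$ is a Whitehead fusion for some ribbon knot $R$. Thus the kernel of the map from the smooth to the topological concordance group consists precisely of the classes of Whitehead fusions. Every class in this kernel contains a homotopy ribbon knot, and there is an algorithm which lists all slice knots. Theorem \ref{thm:genus} describes the topological four--genus in the same way.

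The deep input for these statements is due to others. Quinn \cite{Q82} showed that a topological two--handle contains smooth Casson towers. Freedman \cite{F82} showed that a sufficiently high tower contains a locally flat disk, and we use the sharpening by Cha and Powell \cite{CP16}. It is therefore known that a knot is slice if and only if it bounds a high Casson tower. Our contribution is to engulf the tower in a smooth ball, which turns this criterion into a statement about bands in $S^3$.

In theorem \ref{thm:eta} we bound the amount by which a slice knot can violate Friedl's ribbonness obstruction. If $K$ is slice and has Seifert genus $g$, then the eta invariants in question are even integers of absolute value at most $\max\{0,2g-4\}$. There is no condition on the Alexander polynomial, on the slice disk or on the dimension. For $g\le2$ this shows that the ribbonness obstruction is a sliceness obstruction, and it restores the theorems of Gilmer and Letsche.

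One step of the proof is to extend a character over the slice disk exterior after passing to a higher cover. Averaged vanishing statements of this kind are not new. They are in the spirit of the amenable signature theorems of Cha and Orr \cite{CO12}, \cite{C14}; see also the stable twisted Alexander polynomial obstruction in \cite{St26}. We combine the average with a parity statement and an oscillation bound in order to control the individual invariants.

In section \ref{sec:ex} we answer two questions of \cite{Fr04}. The tensor product obstruction is strictly stronger than the Casson--Gordon obstruction, and it gains strength with every further factor. Moreover both halves of an unknotted two--sphere can fail to be homotopy ribbon disks.

These results fall short of the problem which motivates them. We neither prove nor disprove the ribbon conjecture, and we do not know whether slice knots of genus at least three satisfy the ribbonness obstruction exactly.

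\section{Fusions and Casson towers}\label{sec:basic}

\subsection{Fusions}

Knots and surfaces are oriented, and $-K$ denotes the reversed mirror image of $K$. A \emph{fusion} of a link with $c$ components is a knot obtained from it by attaching $c-1$ disjoint bands. A knot is ribbon if and only if it is a fusion of an unlink.

We write $K\le F$ if there is a smooth concordance which, read from $K$ to $F$, has only births and saddles. This relation is transitive and compatible with connected sums and with $K\mapsto-K$. If $K\le F$ and $K$ is ribbon, then so is $F$.

We call a link $L$ \emph{homotopy ribbon} if it bounds disjoint locally flat disks $D\subset D^4$ such that $\pi_1(S^3\sm L)\to\pi_1(D^4\sm D)$ is onto. We use normal bundles and transversality for locally flat submanifolds as provided by \cite[ch.\ 9]{FQ90}.

\subsection{Tower links}

A \emph{ramified doubling} of a link component replaces it by one or more zero--framed parallel copies, and then replaces each copy by an untwisted Whitehead double with either sign of clasp.

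\begin{definition}
Let $a\cup m$ be the Hopf link. Apply a ramified doubling to $m$, then to each of the resulting components, and so on, for five rounds in all. We call the result $a\cup w$ a \emph{tower link}.

Replace each component of a tower link by any number, possibly zero, of zero--framed parallel copies with arbitrary orientations, and add any number of split unknots. A fusion of such a link is called a \emph{Whitehead fusion}.
\end{definition}

The sublink $w$ is an unlink. Tower links are the Kirby diagrams of Casson towers of height five \cite[sec.\ 2]{F82}, \cite{CP16}. More precisely, such a tower $T$ is obtained from a four--ball by deleting open neighborhoods of the standard disks bounded by $w$. In particular $T$ is a one--handlebody. Its attaching circle is $a$, and a sixth stage would be attached along the zero--framed meridians of $w$. If one attaches ordinary two--handles along these meridians instead, then one recovers the four--ball, and $w$ consists of the belt circles. The same description holds for other heights, with one round of doubling for each stage.

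We need the following two results.

\begin{theorem}[{\cite[thm.\ A]{CP16}}]\label{thm:CP}
A Casson tower of height four contains a framed locally flat disk whose boundary is the framed attaching circle.
\end{theorem}

\begin{theorem}[{\cite[sec.\ 2.2]{Q82}, cf.\ \cite[sec.\ 5]{Go05}}]\label{thm:Q}
Let $X$ be a smooth four--manifold. Let $f\colon D^i\times\R^{4-i}\to X$ be a topological embedding such that $f^{-1}(\partial X)=\partial D^i\times\R^{4-i}$ and such that $f$ is smooth near this set.
\begin{enumerate}
\item If $i=1$, then $f$ is ambiently isotopic, relative to $\partial X$, to an embedding which is smooth near $D^1\times0$.
\item If $i=2$, then the image of $f$ contains a smoothly embedded Casson handle with attaching circle $f(\partial D^2\times0)$.
\end{enumerate}
\end{theorem}

\section{Slice knots as Whitehead fusions}

\subsection{Whitehead fusions are homotopy ribbon}

It is well known that theorem \ref{thm:CP} makes tower links slice. We use the fifth stage to control the fundamental group.

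\begin{lemma}\label{lem:tower}
Every tower link is homotopy ribbon.
\end{lemma}

\begin{proof}
Write the tower $T$ as its first stage together with towers $T_1,\dots,T_s$ of height four. By theorem \ref{thm:CP} each $T_j$ contains a topological two--handle $h_j$ with the same framed attaching region. The union $h$ of the first stage and the $h_j$ is homeomorphic to a standard two--handle with attaching circle $a$. Let $D$ be its core. Then $D$ and the standard disks for $w$ are slice disks for $a\cup w$, and their complement is homotopy equivalent to $T\sm D$.

Let $E_j$ be the closure of $T_j\sm h_j$. It meets $h$ in a solid torus whose core is the belt circle $b_j$ of $h_j$. In $\partial h$ this circle is a Whitehead double of a meridian of $a$. It has linking number zero with $a$, so it is trivial in $\pi_1(h\sm D)=\Z$. Killing $b_j$ in $\pi_1(E_j)$ gives $\pi_1(T_j)$. By van Kampen's theorem
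\[\pi_1(T\sm D)=\Z*\pi_1(T_1)*\dots*\pi_1(T_s).\]
The first factor is generated by a meridian of $a$. The factor $\pi_1(T_j)$ is generated by loops in $E_j\cap\partial T$. Hence $\pi_1(\partial T\sm a)$ maps onto $\pi_1(T\sm D)$. Since $\partial T$ is the zero--surgery on $w$, the group $\pi_1(\partial T\sm a)$ is a quotient of $\pi_1(S^3\sm(a\cup w))$.
\end{proof}

\begin{proposition}\label{prop:hr}
Every Whitehead fusion is homotopy ribbon, and in particular slice.
\end{proposition}

\begin{proof}
We check that each step of the construction preserves the property of lemma \ref{lem:tower}. Zero--framed parallel copies of a component bound parallel copies of its disk. The new exterior is the old one together with $D^2\times\Sigma$, where $\Sigma$ is a planar surface, and $\pi_1(D^2\times\Sigma)$ is carried by $\partial D^2\times\Sigma\subset S^3$. A split unknot adds a free factor generated by its meridian.

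Finally the bands give a cobordism in $S^3\times I$ with only saddles. Its exterior is obtained from the exterior of either end by attaching two--handles. So the group of the fusion maps onto the group of the cobordism, which in turn maps onto the group of the resulting disk.
\end{proof}

\subsection{Engulfing a tower}

\begin{lemma}\label{lem:engulf}
Let $T$ consist of the first five stages of a Casson handle which is smoothly embedded in the interior of $D^4$. Then there is a smooth ball $B$ in the interior of $D^4$ which is the union of $T$ and of two--handles attached along the zero--framed meridians of $w$.
\end{lemma}

\begin{proof}
Let $B_0$ be the abstract union of $T$ and these two--handles. It is a ball, so it embeds in the interior of $D^4$. We get a second embedding of $T$, and we may assume that the two embeddings induce the same orientation. It suffices to show that they are isotopic, since the ambient isotopy then carries $B_0$ to the required ball.

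Recall that $T$ consists of a zero--handle and of one--handles. After an isotopy the embeddings agree on the zero--handle. Its complement is simply connected and four--dimensional, so after a further isotopy they agree on the cores of the one--handles. On each core the two normal framings differ by an element of $\pi_1(SO(3))=\Z/2$. These elements all vanish if the two embeddings induce the same spin structure on $T$.

The meridians of $w$ form a basis of $H_1(T)$. Hence there is exactly one spin structure on $T$ which extends over two--handles attached to them with even framings. The second embedding obviously induces it. For the given embedding each meridian bounds the immersed core of a kinky handle of the sixth stage. The framing which extends over the normal bundle of this core differs from the zero framing by twice the signed number of double points. So the given embedding induces the same spin structure.
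\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:genus}
A knot $K$ bounds a connected locally flat surface of genus $g$ in $D^4$ if and only if there is a connected smooth cobordism of genus $g$ in $S^3\times I$ from $K$ to a Whitehead fusion. This cobordism can be chosen to have only births and saddles.
\end{theorem}

\begin{proof}
One implication follows from proposition \ref{prop:hr}. For the other let $S$ be a locally flat surface of genus $g$ bounded by $K$. We can assume that $S$ and its normal bundle are smooth near $K$. Decompose $S$ into a collar, $2g$ one--handles and a disk. Apply theorem \ref{thm:Q} (1) to the thickened one--handles and shrink them. Then the complement $S_0$ of an open disk in $S$ is smooth, and so is a disk bundle over a neighborhood of $S_0$.

Over the remaining disk the open normal bundle is an embedded copy of $D^2\times\R^2$ in the exterior of $S_0$, smooth near its boundary. By theorem \ref{thm:Q} (2) it contains a smooth Casson handle with attaching circle $a=\partial S_0\sm K$. Let $T$ denote its first five stages, so that $T\cap S_0=a$.

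Choose $B=T\cup h_1\cup\dots\cup h_n$ as in lemma \ref{lem:engulf}. The attaching circles of the $h_i$ are disjoint from $a$. Make $S_0$ transverse to the cores of the $h_i$ and make the handles thin. Then $S_0$ meets each $h_i$ in finitely many parallel copies of its cocore. Their boundaries are parallel copies of a component of $w$ in $\partial B=S^3$. They are zero--framed because they bound disjoint disks in $B$. Thus
\[L:=S_0\cap\partial B\]
is obtained from the tower link $a\cup w$ by taking parallel copies of the components of $w$.

The part of $S_0$ outside the interior of $B$ is $S_0$ with finitely many open disks removed. It is connected and has genus $g$. Since $B$ is a smoothly embedded ball, the closure of $D^4\sm B$ is diffeomorphic to $S^3\times I$. So we have a connected smooth cobordism of genus $g$ from $L$ to $K$.

Put this cobordism into normal form (cf.\ \cite{KSS82}). Read from $L$ it consists of births, followed by disjoint bands, followed by deaths. As the cobordism is connected, the bands connect all components of the union of $L$ and the newborn unknots. Perform first a set of bands which connects them in the pattern of a tree. The result is a Whitehead fusion $F$. The remaining cobordism is connected, has genus $g$, and read from $K$ to $F$ it has only births and saddles.
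\end{proof}

\begin{theorem}\label{thm:fusion}
For a knot $K$ the following are equivalent.
\begin{enumerate}
\item $K$ is topologically slice.
\item $K$ is smoothly concordant to a Whitehead fusion.
\item $K\le F$ for some Whitehead fusion $F$.
\item $K\#R$ is a Whitehead fusion for some ribbon knot $R$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{thm:genus} with $g=0$ shows that (1) implies (3). Assume (3) and let $R=F\#-F$, which is ribbon. We have $K\#-K\le K\#-F$, so $K\#-F$ is ribbon. The sum of a Whitehead fusion and a ribbon knot is a Whitehead fusion. Hence so is $K\#R=F\#(K\#-F)$, which gives (4). Clearly (4) implies (2), and (2) implies (1) by proposition \ref{prop:hr}.
\end{proof}

\begin{corollary}\label{cor:hr}
Every slice knot is smoothly concordant to a homotopy ribbon knot. It becomes homotopy ribbon after connected sum with a smoothly ribbon knot.
\end{corollary}

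\begin{corollary}
There is an algorithm which, given a knot diagram and a number $g$, halts if and only if the knot has topological four--genus at most $g$. In particular the slice knots form a recursively enumerable set.
\end{corollary}

\begin{proof}
List the diagrams of Whitehead fusions. Also list the finite sequences of Reidemeister moves, births and oriented saddles which start at the given diagram and describe a connected surface of genus at most $g$. Halt when such a sequence ends at a diagram in the first list. By theorem \ref{thm:genus} this is correct.
\end{proof}

\section{The ribbonness obstruction for slice knots}

By corollary \ref{cor:hr} a slice knot satisfies every obstruction to being homotopy ribbon after a ribbon knot has been added. We now study how much of this survives for the knot itself.

\subsection{Metabelian eta invariants}

We recall the setting of \cite{Fr04}. Let $M_K$ be the zero--surgery on $K$, let $M_k$ be its $k$--fold cyclic cover, and put $\Lambda=\Z[t,t^{-1}]$ and $H=H_1(M_K,\Lambda)$. The maximal metabelian quotient of $\pi_1(M_K)$ is $\Z\ltimes H$. Given a character $\chi\colon H/(t^k-1)\to S^1$ and $u\in S^1$ define
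\[\beta_{(u,\chi)}\colon\pi_1(M_k)\to k\Z\ltimes H\to S^1,\qquad (kn,h)\mapsto u^n\chi(h).\]
Let $\alpha_{(z,\chi)}\colon\pi_1(M_K)\to U(k)$ be the representation induced from $\beta_{(z^k,\chi)}$.

We write $\eta(M,\alpha)$ for the reduced eta invariant of \cite{APS75}. If $M=\partial W$ and $\alpha$ extends over $W$, then
\begin{equation}\label{eq:aps}
\eta(M,\alpha)=\sign_\alpha(W)-\dim(\alpha)\sign(W).
\end{equation}
This holds also when $W$ is the exterior of a locally flat slice disk, by the remark following \cite[thm.\ 4.7]{Fr04}. With $\sigma_\omega(K)$ the Levine--Tristram signature, the induction formula reads (cf.\ \cite[prop.\ 5.4]{Fr04})
\begin{equation}\label{eq:ind}
\eta(M_K,\alpha_{(z,\chi)})=\eta(M_k,\beta_{(z^k,\chi)})+\sum_{\omega^k=1}\sigma_\omega(K).
\end{equation}

Now let $K$ be slice, let $N$ be the exterior of a slice disk and let $A=H_1(N,\Lambda)$. Denote by $TA$ its $\Z$--torsion submodule. Then
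\[P:=\Ker\{H\to A/TA\}\]
is a metabolizer for the Blanchfield pairing \cite[thm.\ 2.1]{Fr04}. We call $(k,z,\chi)$ \emph{admissible} if $z\in S^1$ is transcendental and $\chi\colon H/(t^k-1)\to S^1$ has prime power order and vanishes on $P$. The number $k$ is arbitrary.

Friedl's ribbon theorem \cite[thm.\ 8.3]{Fr04} says that for a ribbon disk $\eta(M_K,\alpha_{(z,\chi)})=0$ for all admissible triples with $\alpha_{(z,\chi)}$ irreducible. A knot has \emph{zero ribbonness obstruction} if this conclusion holds for some metabolizer.

\begin{theorem}\label{thm:eta}
Let $K$ be a topologically slice knot of Seifert genus $g$. For every admissible $(k,z,\chi)$ the number $\eta(M_K,\alpha_{(z,\chi)})$ is an even integer, and
\[|\eta(M_K,\alpha_{(z,\chi)})|\le\max\{0,\,2g-4\}.\]
\end{theorem}

\subsection{Average, parity and oscillation}

Fix an admissible triple and let $p^a$ be the order of $\chi$. We will use the following well--known observation of Casson and Gordon \cite{CG86}. Let $X$ be a finite cyclic cover of $M_K$ or of $N$, with its natural map $\epsilon\colon\pi_1(X)\to\Z$. If $\psi$ is a character of $p$--power order and $u$ is transcendental, then
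\begin{equation}\label{eq:acyclic}
H_*(X;u^\epsilon\psi)=0.
\end{equation}
Indeed, the twisted chain complex is defined over $\Z[\zeta][s,s^{-1}]$, where $\zeta$ is a root of unity of $p$--power order. Modulo the prime above $p$ it computes the $\F_p$--homology of the infinite cyclic cover, which is finite. So it is acyclic over $\F_p(s)$, hence over $\Q(\zeta)(s)$, and we can put $s=u$.

\begin{lemma}\label{lem:average}
There is an $m\ge1$ such that, with $z_j=ze^{2\pi ij/km}$,
\[\sum_{j=0}^{m-1}\eta(M_K,\alpha_{(z_j,\chi)})=0.\]
\end{lemma}

\begin{proof}
Let $B$ be the image of $H$ in $A$. Since $\chi$ vanishes on $P$ it defines a character of $B/p^aB$. By the Artin--Rees lemma there is a $b$ with $B\cap p^bA\subset p^aB$. So $\chi$ is defined on a subgroup of $A/p^bA$, and it extends to a character $\chi'$ of that group. The module $A$ is finitely generated and $t-1$ acts invertibly on it, so $A/p^bA$ is finite. Hence $\chi'$ factors through $A/(t^{km}-1)$ for some $m$.

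Consider the $km$--dimensional representation $\alpha_{(z,\chi')}$ of $\pi_1(N)$. Its twisted homology vanishes by \eqref{eq:acyclic}, and $\sign(N)=0$. By \eqref{eq:aps} its restriction to $M_K$ has zero eta invariant. This restriction is induced from the character $(kmn,h)\mapsto z^{kmn}\chi(h)$ of $km\Z\ltimes H$. Inducing first to $k\Z\ltimes H$ gives the sum of the $\beta_{(u,\chi)}$ with $u^m=z^{km}$. So the restriction is the direct sum of the $\alpha_{(z_j,\chi)}$.
\end{proof}

\begin{lemma}\label{lem:parity}
The number $\eta(M_K,\alpha_{(z,\chi)})$ is an even integer.
\end{lemma}

\begin{proof}
We first show that $(M_k,\beta_{(1,\chi)})$ is null--bordant over $\Z/p^a$. Let $F\subset M_K$ be a capped--off Seifert surface of genus $g$. It bounds a three--manifold $Y\subset N$ which lifts to the infinite cyclic cover. The kernel of $H_1(F)\to H_1(Y;\Q)$ is a half--rank summand on which the Seifert pairing vanishes. Represent a basis of it by disjoint simple closed curves $c_1,\dots,c_g$ on the Seifert surface. Their lifts are $\Z$--torsion in $A$, so they lie in $P$.

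Attach zero--framed two--handles to $M_K\times I$ along the $c_i$. This turns $F$ into a sphere, along which we attach a three--handle. The new boundary component is the zero--surgery $M_c$ on the link $c_1\cup\dots\cup c_g\subset S^3$ (cf.\ \cite{CHL10}). The $k$--fold cyclic cover is a cobordism from $M_k$ to $k$ copies of $M_c$. The character $\beta_{(1,\chi)}$ extends over it because $\chi$ vanishes on $P$. The linking matrix of the $c_i$ is zero, so $H_1(M_c)$ is free abelian. Every map $H_1(M_c)\to\Z/p^a$ therefore lifts to $\Z$. As $\Omega_3(\Z)=0$, our claim follows.

Since $H_2(\Z/p^a)=0$, the projection $\Omega_3(\Z\times\Z/p^a)\to\Omega_3(\Z/p^a)$ is an isomorphism. So $M_k$ bounds a four--manifold $V$ over which $\beta=\beta_{(z^k,\chi)}$ extends. For any unitary character $\gamma$ of $\pi_1(V)$, duality and the exact sequence of $(V,M_k)$ give
\[\sign_\gamma(V)\equiv e(V)+\dim H_0(M_k;\gamma)+\dim H_1(M_k;\gamma)\pmod2,\]
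where $e$ is the Euler characteristic. Apply this to $\beta$ and to the trivial character. By \eqref{eq:aps} and \eqref{eq:acyclic} we see that $\eta(M_k,\beta)$ is an integer congruent to $1+b_1(M_k)$ modulo two.

Now $b_1(M_k)=1+\operatorname{rank}H/(t^k-1)$. This rank is even, since the roots of $\Delta_K$ on the unit circle come in conjugate pairs and $\pm1$ are not roots. Hence $\eta(M_k,\beta)$ is even. The sum in \eqref{eq:ind} is even as well, because $\sigma_\omega=\sigma_{\bar\omega}$, $\sigma_1=0$, and $\sigma_{-1}$ is even.
\end{proof}

The next lemma holds for every knot. The point is that the bound does not grow with $k$.

\begin{lemma}\label{lem:osc}
If $\chi$ is non--trivial, then for all $z,z'\in S^1$
\[|\eta(M_K,\alpha_{(z,\chi)})-\eta(M_K,\alpha_{(z',\chi)})|\le2g-2.\]
\end{lemma}

\begin{proof}
By \eqref{eq:ind} it suffices to compare $\beta_{(u,\chi)}$ and $\beta_{(u',\chi)}$ on $M_k$. The image of $H_1(F)$ generates the $\Lambda$--module $H$. So there is a lift $F_0\subset M_k$ of $F$ on which $\beta_{(1,\chi)}$ restricts to a non--trivial character $\chi_0$. Then $\dim H_1(F_0;\chi_0)=2g-2$. Note that $F_0$ is dual to $\epsilon\colon\pi_1(M_k)\to\Z$.

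Let $V$ be $M_k\times[0,1]$ with an open tubular neighborhood of $F_0\times\frac12$ removed. For a loop in $V$ let $n$ and $n'$ be its intersection numbers with $F_0\times[0,\frac12]$ and $F_0\times[\frac12,1]$. Define a character $\gamma$ of $\pi_1(V)$ by multiplying the pull--back of $\beta_{(1,\chi)}$ by $u^n(u')^{n'}$. On the two copies of $M_k$ it restricts to $\beta_{(u,\chi)}$ and $\beta_{(u',\chi)}$.

The third boundary component $F_0\times S^1$ has zero eta invariant. Indeed, $\chi_0$ has finite cyclic image, so it extends over a handlebody $U$ bounded by $F_0$. The manifold $U\times S^1$ has a spine which can be pushed into its boundary, so all its twisted intersection forms vanish.

By Novikov additivity $\sign(V)=0$. Furthermore $V$ is obtained from a collar on $M_k\times0$ by attaching the product of $F_0$ with a two--dimensional one--handle. Hence
\[H_2(V,M_k\times0;\gamma)\cong H_1(F_0;\chi_0).\]
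Classes coming from the boundary lie in the radical of the intersection form, so $|\sign_\gamma(V)|\le2g-2$. The lemma follows from \eqref{eq:aps}.
\end{proof}

\subsection{Proof of the theorem and consequences}

\begin{proof}[Proof of theorem \ref{thm:eta}]
Evenness is lemma \ref{lem:parity}. If $\chi$ is trivial, then the eta invariant is a sum of Levine--Tristram signatures at transcendental points, and these vanish. So let $\chi$ be non--trivial and assume $\eta(M_K,\alpha_{(z,\chi)})\neq0$. By lemma \ref{lem:average} there is a $j$ for which $\eta(M_K,\alpha_{(z_j,\chi)})$ is non--zero and has the opposite sign. The triple $(k,z_j,\chi)$ is admissible, so this value has absolute value at least two by lemma \ref{lem:parity}. Lemma \ref{lem:osc} now gives
\[|\eta(M_K,\alpha_{(z,\chi)})|+2\le2g-2.\qedhere\]
\end{proof}

It is explained in \cite[sec.\ 8]{Fr04} that the obstructions of Gilmer and Letsche are contained in the ribbonness obstruction. We obtain the following.

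\begin{corollary}
Every topologically slice knot of Seifert genus at most two has zero ribbonness obstruction. It has zero Letsche obstruction, and it has zero Gilmer obstruction for all Seifert surfaces and all primes.
\end{corollary}

\begin{remark}
Friedl's potential counterexample to the ribbon conjecture \cite[prop.\ 8.9]{Fr04} has a unique metabolizer. For the character used there the eta invariant is a non--zero constant as $z$ ranges over the transcendental numbers. So this knot is not slice, by lemma \ref{lem:average} alone. More generally, a slice knot can violate the ribbonness obstruction only through an eta invariant which changes sign as a function of $z$.
\end{remark}

\begin{question}
Can the bound in theorem \ref{thm:eta} be replaced by zero for $g\ge3$?
\end{question}

\section{Examples}\label{sec:ex}

\subsection{Tensor products}

By \cite[thm.\ 4.7]{Fr04} a slice knot has the following property. For pairwise coprime prime powers $k_1,\dots,k_s$ there are metabolizers of the linking pairings on the groups $H/(t^{k_i}-1)$ such that
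\[\eta(M_K,\alpha_{(z_1,\chi_1)}\otimes\dots\otimes\alpha_{(z_s,\chi_s)})=0.\]
Here the factors are irreducible, the $\chi_i$ vanish on the metabolizers, their orders are powers of one prime, and the $z_i$ and their product are transcendental. We call this the \emph{$s$--fold obstruction}. For $s=1$ and algebraically slice knots it is equivalent to the Casson--Gordon obstruction \cite[thm.\ 5.5]{Fr04}. The case $r=2$ of the next proposition answers \cite[question 4.8]{Fr04}.

\begin{proposition}[Example 1]
For every $r\ge2$ there is an algebraically slice knot whose $s$--fold obstruction is zero for all $s<r$ and non--zero for $s=r$.
\end{proposition}

\begin{proof}
Let $p,q_1,\dots,q_r$ be distinct primes. Let $T_i$ be the $(p,q_i)$ torus knot and let $R$ be the connected sum of the knots $T_i\#-T_i$. Then $R$ is ribbon and $H=\bigoplus H_i$ with $H_i=(\Lambda/\Phi_{pq_i})^2$. For a prime power $k$ the group $H_i/(t^k-1)$ is a $p$--group if $q_i\mid k$, is a $q_i$--group if $p\mid k$, and is zero otherwise. Hence a character of $H/(t^k-1)$ of prime power order is non--trivial on at most one $H_i$.

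The group $X_i=H_i/(t^{q_i}-1)$ is a non--zero vector space over $\F_p$. Choose a representative $\tilde x_i\in H_i$ of each $x_i\in X_i$ and put $X=\prod X_i$. For each $x\in X$ and each non--empty $I\subset\{1,\dots,r\}$ choose a curve in $S^3\sm R$, of linking number zero with $R$, which represents $x_I=\sum_{i\in I}\tilde x_i$. After crossing changes among them these curves form an unlink. Let $C$ be a sum of many right--handed trefoils. Form the satellite $S$ of $R$ along all these curves, with companion $C$ if $|I|$ is odd and $-C$ if $|I|$ is even.

The knots $S$ and $R$ have isometric Blanchfield and linking pairings \cite[prop.\ 7.3]{Fr04}, so $S$ is algebraically slice. A tensor product as above equals $\alpha_{(z,\chi)}$ with $k=\prod k_i$, $z=\prod z_i$ and $\chi=\prod\chi_i$ \cite[prop.\ 4.6]{Fr04}. Litherland's satellite formula \cite{Li84} (cf.\ \cite[thm.\ 7.6]{Fr04}), which holds for any $k$, gives
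\[\eta(M_S,\alpha_{(z,\chi)})-\eta(M_R,\alpha_{(z,\chi)})
=\sum_{j=1}^k\sum_{x\in X}\sum_{I}(-1)^{|I|+1}\sigma_{\chi(t^jx_I)}(C).\]
We may include $I=\emptyset$ in the sum, as $\sigma_1(C)=0$.

If there are fewer than $r$ factors, then $\chi$ is trivial on some $H_i$. The terms for $I$ and $I\cup\{i\}$, with $i\notin I$, cancel. So $S$ has the same eta invariants as the slice knot $R$, and its $s$--fold obstruction is zero for $s<r$.

Now take $k_i=q_i$ for $i=1,\dots,r$, and fix the $z_i$. For any choice of metabolizers there are non--trivial characters $\chi_i$ of $X_i$ which vanish on them. The corresponding representations are irreducible because $q_i$ is prime. For $I\neq\emptyset$ the values $\chi(t^jx_I)$, $x\in X$, are equally distributed over the $p$--th roots of unity. The right hand side therefore equals
\[\frac{k|X|}{p}\sum_{\omega^p=1}\sigma_\omega(C).\]
This is non--zero and proportional to the number of trefoils in $C$. There are only finitely many $\chi$, so for large $C$ it exceeds all the numbers $\eta(M_R,\alpha_{(z,\chi)})$ in absolute value. Hence the $r$--fold obstruction of $S$ is non--zero.
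\end{proof}

\subsection{Doubly slice knots}

In \cite[question 8.5]{Fr04} it is asked whether one of the two halves of an unknotted two--sphere must be a homotopy ribbon disk. We answer this with a two--knot surgery, an operation which Hillman \cite{Hi17} used for embedded three--manifolds.

\begin{proposition}[Example 2]
Let $J$ be a non--trivial knot. There is a smoothly unknotted two--sphere in $S^4$ which meets $S^3$ in $J\#-J$ and neither half of which is a homotopy ribbon disk.
\end{proposition}

\begin{proof}
The one--twist spin $S$ of $J$ is unknotted \cite{Z65}. It meets $S^3$ in $J\#-J$, and the exteriors $N_1,N_2$ of its halves both have the group of $J$. Choose a circle $\gamma_i$ in the interior of $N_i$ which represents a non--trivial element of the commutator subgroup. This element has infinite order. Replace a neighborhood $S^1\times D^3$ of each $\gamma_i$ by the exterior $E$ of the spun trefoil, with the meridian in place of $\gamma_i$.

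Along a null--homotopic circle this operation is connected sum with $S^4$ or with the Gluck twist on the spun trefoil, which is again $S^4$ \cite{Gl62}. Each $\gamma_i$ is null--homotopic in its hemisphere, so both hemispheres remain standard balls. Both circles are null--homotopic in $S^4\sm S$, whose group is $\Z$, so the sphere remains smoothly unknotted.

The group of the new $i$--th exterior is $\pi_1(N_i)*_\Z\pi_1(E)$. The knot group maps into the first factor, which is a proper subgroup.
\end{proof}

The example concerns the two given disks only. The knot $J\#-J$ is ribbon, and the question whether all doubly slice knots are ribbon remains open.

\end{document}
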